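\documentclass[oneside,a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{Measure and factor rigidity of commuting automorphisms}
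\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A35, 37A15}
\keywords{Rigidity, invariant measures, factors, joinings, entropy rank}

\begin{abstract}
Let $d>2$, and consider a zero-entropy $\Z^d$-action by automorphisms of a
compact abelian group $X$ whose subactions of rank $d-1$ have completely
positive entropy. We prove that every invariant probability measure is,
conditionally on the Pinsker algebra of such a subaction, the Haar measure
on a coset of a closed subgroup. We deduce that every measurable factor of
the Haar measure is the quotient of an algebraic factor by a compact group
of affine maps. This group is finite if $X$ is connected and its dual module
is Noetherian. The results hold more generally for actions of pure rank
$r$, where $2\le r<d$. The measure need not be ergodic, the action need not be
irreducible, and $X$ may be connected and of infinite dimension.
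\end{abstract}

\maketitle

\section{Introduction}

One ergodic automorphism of a compact abelian group has far too many
invariant measures and measurable factors for any classification. When
several automorphisms commute and the joint action has zero entropy, both
are expected to come from algebra, apart from a part that entropy does not
detect. For connected groups of finite dimension this is a theorem of
Einsiedler and Lindenstrauss \cite{EL}. Here we study actions of higher
entropy rank, for which individual automorphisms have infinite entropy and
the connected groups have infinite dimension.

We first fix some terminology. An {\it algebraic $\Z^d$-action\/}
$(X,\alpha)$ is an action of $\Z^d$ by continuous automorphisms of a compact
metrizable abelian group. We write $\lambda$ for the Haar probability measure
and $\alpha^\Lambda$ for the restriction of $\alpha$ to a subgroup $\Lambda$.
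An {\it affine automorphism\/} is a continuous group automorphism followed by
a translation. Let $2\le r<d$. Call a subgroup $\Lambda\subset\Z^d$ of rank
$r$ {\it regular\/} if $\alpha^\Lambda$ has completely positive entropy with
respect to $\lambda$. We say that a mixing action has {\it pure rank $r$\/} if
\begin{enumerate}
\item its restriction to every subgroup of rank $r+1$ has zero entropy, and
\item every subgroup of rank $d-1$ contains a regular subgroup.
\end{enumerate}
For $r=d-1$ these are the actions studied by Bhattacharya in \cite{B}. An
example is the $\Z^3$-action dual to
$\Z[u_1^{\pm1},u_2^{\pm1},u_3^{\pm1}]/(1+u_1+u_2,\,u_3-2)$; see \cite{EW}.

Our main results are the following.

\begin{theorem}\label{measures}
Let $(X,\alpha)$ have pure rank $r$, and let $\mu$ be an $\alpha$-invariant
Borel probability measure. The Pinsker algebra $\Pi$ of
$(X,\mu,\alpha^\Lambda)$ is the same for all regular subgroups $\Lambda$.
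Almost every conditional measure of $\mu$ over $\Pi$ is the Haar measure on a
coset of a closed subgroup of $X$.
\end{theorem}

\begin{theorem}\label{factors}
Let $(X,\alpha)$ have pure rank $r$, and let $\cA$ be an invariant
$\sigma$-algebra of $(X,\lambda)$. There are a closed invariant subgroup $X'$
and a compact group $G$ of affine automorphisms of $X/X'$, normalized by the
action, such that $\cA$ is the preimage of the $\sigma$-algebra of
$G$-invariant sets, modulo null sets. If $X$ is connected and its dual module
is Noetherian, then $G$ is finite.
\end{theorem}

Theorem \ref{measures} also describes all joinings (Corollary
\ref{joinings}). Applied to the measure on the graph of an equivariant map,
it gives the isomorphism rigidity theorem of \cite{B} for $d>2$.

\medskip
In entropy rank one, measure rigidity begins with Rudolph \cite{R} and Katok
and Spatzier \cite{KS}. Its application to isomorphisms, through a joining
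argument of Thouvenot, is in \cite{KKS}. The general results for solenoids
are Theorem 1.3 of \cite{EL} and its corollary on factors, of which our two
theorems are higher rank counterparts. In higher entropy rank, Einsiedler
\cite{E} treated zero-dimensional groups under ergodicity assumptions on
subactions. For connected groups the only measure classification we know is
that of Einsiedler and Ward \cite{EW}. It concerns totally ergodic measures
for $\Z^3$-actions annihilated by an expanding and a triangular polynomial.
Cosets also appear as one-site conditional measures of group cellular
automata, in work of Pivato and Tal (see \cite{T}). The theorem of \cite{B}
needs no assumption on the shape of the defining polynomials, but it concerns
only maps.

The main new step is Proposition \ref{prop}. It compares the entropy of an
arbitrary invariant measure with that of the Haar measure on arbitrary large
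regions of $\Z^d$, and extends Rudolph's identity
$h_\mu(\times2)/\log2=h_\mu(\times3)/\log3$. We prove it by a tiling argument
in the spirit of Ornstein and Weiss \cite{OW}. Linear versions of their
tilings appear in work of Elek and in \cite{JL}. The proposition allows us to
transfer independence from the Haar measure to $\mu$. We then use a
quantitative form of the key idea of \cite{B}: a difference of two points
which has small entropy is almost independent of either point, given the
Pinsker algebra.

Two questions are not settled here. The subgroup in Theorem \ref{measures}
can depend on the point (see \cite{E2} for examples in rank one), and we do
not prove that it takes essentially finitely many values when $X$ is
connected and $\mu$ is ergodic. Also, isomorphism rigidity fails for some
mixing zero-entropy actions on zero-dimensional groups \cite{B1}. Whether it
can fail on connected groups is asked in \cite{B} and \cite{EW}. Our method
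does not reach maps from an action of lower rank to one of higher rank, so
this question remains open.

\section{Background}

Let $R_d=\Z[u_1^{\pm1},\dots,u_d^{\pm1}]$, and for a subgroup $\Lambda$ let
$R_\Lambda$ be the subring spanned by the monomials $u^n$, $n\in\Lambda$.
The dual $M$ of $X=X_M$ is an $R_d$-module. We regard $a\in M$ as a
homomorphism to $\T=\R/\Z$, so that $(u^na)(x)=a(\alpha^nx)$, and put
$\chi_a=\exp(2\pi i a)$. The distance from $t\in\T$ to $0$ is $\|t\|$. On
$\R^d$ we use the maximum norm, and $I_t=[-t,t]^d$. For $K\subset\R^d$ and
$F\subset\Z^d$ put $K^t=K+I_t$ and $F^{+k}=F^k\cap\Z^d$.

We need two standard results on algebraic actions.

\begin{lemma}[\cite{LSW,S}]\label{lsw}
Let $\alpha$ be mixing, with dual module $M$, and let $\Lambda\ne0$. Then
$\alpha^\Lambda$ has zero entropy if and only if $\p\cap R_\Lambda$ is
non-principal for every prime $\p$ associated with $M$. It has completely
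positive entropy if and only if all these ideals are principal.
\end{lemma}

\begin{lemma}[{\cite[Corollary 6.3]{S}}]\label{filt}
A Noetherian module $M$ embeds in a module having a finite filtration whose
quotients are of the form $R_d/\p$, with $\p$ associated with $M$.
\end{lemma}

Call a prime $\p$ {\it admissible\/} if the action dual to $R_d/\p$ is mixing
and $R_d/\p$ has Krull dimension $r$. The fraction field $\K$ of $R_d/\p$ then
has transcendence degree $r-1$ in characteristic zero and $r$ in positive
characteristic. A subgroup $\Lambda$ of rank $r$ is {\it regular for $\p$\/}
if $R_\Lambda/(\p\cap R_\Lambda)$ has Krull dimension $r$ as well. In that
case $\p\cap R_\Lambda$ is principal and non-zero, and $\K$ is algebraic over
the subfield generated by $R_\Lambda$. Such subgroups exist, since a
transcendence basis can be chosen among the $u_i$.

Suppose that $\alpha$ has pure rank $r$ and that $\p$ is associated with $M$.
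If $R_d/\p$ had dimension greater than $r$, some $r+1$ coordinate vectors
would span a subgroup $\Lambda$ with $\p\cap R_\Lambda$ principal. Lemma
\ref{lsw} excludes this. The same lemma now shows that $\p$ is admissible,
and that every regular subgroup is regular for $\p$.

For a measure preserving action and a partition $\cP$, we write $\cP^F$ for
the join of the translates of $\cP$ indexed by $F$. The relative entropy of
the subaction of $\Lambda$ is denoted by $h_\Lambda(\,\cdot\,|\,\cdot\,)$.
Besides the Abramov--Rokhlin addition formula we use the following facts.

\begin{lemma}\label{pinsker}
Let $\Lambda\cong\Z^r$ act on a standard probability space, with Pinsker
algebra $\Pi$.
\begin{enumerate}
\item Every factor is conditionally independent of $\Pi$ over its own Pinsker
algebra.
\item For each finite partition $\cA$ and $\tau>0$ there is $q\ge1$ such that
$H(\cA^F|\Pi)\ge|F|(H(\cA|\Pi)-\tau)$ for all finite $F\subset q\Lambda$.
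\end{enumerate}
\end{lemma}

The first is the disjointness theorem of \cite{GTW}. The second is
\cite[Theorem 2.13]{RW}. The freeness assumed there is removed by taking the
product with a free weakly mixing action of zero entropy. Ergodicity is
removed by ergodic decomposition, since (2) says that
$h_{q\Lambda}(\cA|\Pi)\to H(\cA|\Pi)$.

\section{Size and entropy of large regions}

Let $E$ be a finite set generating $M$. For finite $F\subset\Z^d$ put
$$B(F,\delta)=\{x\in X:\ \|(u^ne)(x)\|\le\delta\text{ for all }n\in F,\ e\in E\}.$$
Two elementary observations will be used repeatedly. By a maximal packing, a
closed set $Z$ is covered by at most
\begin{equation}\label{pack}
\lambda\big(Z+B(F,\delta/2)\big)\big/\lambda\big(B(F,\delta/2)\big)
\end{equation}
translates of $B(F,\delta)$. Next, suppose that $B(F,\delta)$ is covered by
$m_i$ translates of $B(F_i,\delta)$ for $1\le i\le j$. Taking differences in
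the largest cell of the common refinement gives
\begin{equation}\label{diff}
\lambda\big(B(F\cup F_1\cup\dots\cup F_j,2\delta)\big)\ge
\lambda\big(B(F,\delta)\big)/(m_1\cdots m_j).
\end{equation}

We fix a basis $b_1,\dots,b_r$ of each subgroup $\Lambda$ of rank $r$. A
{\it discrete $\Lambda$-box\/} of side $L$ is a translate in $\Z^d$ of
$\{\sum m_ib_i:0\le m_i<L\}$. Our first lemma says that thickening such a box,
or increasing the precision, costs only a boundary term.

\begin{lemma}\label{thick}
Suppose that $M$ has a finite filtration with quotients $R_d/\p_j$, that the
$\p_j$ are admissible, and that $\Lambda$ is regular for each of them. There
are $w,\delta_0,C>0$ such that, for every discrete $\Lambda$-box $F$ of side
$L$ and every $k\ge1$, the set $B(F^{+w},\delta_0)$ is covered by
$\exp(Ck(k+L)^{r-1})$ translates of $B(F^{+k},2^{-k})$.
\end{lemma}

{\it Proof.\/} The elements of $\Sigma=R_\Lambda\setminus\bigcup_j\p_j$ act
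injectively on $M$. Since each $\p_j\cap R_\Lambda$ has height one,
$\Sigma^{-1}(R_\Lambda/(\p_j\cap R_\Lambda))$ is a field, and
$\Sigma^{-1}(R_d/\p_j)$ is a finite extension of it. Thus $\Sigma^{-1}M$ is
finitely generated over $\Sigma^{-1}R_\Lambda$. Put
$E_w=\{u^ne:|n|\le w,\ e\in E\}$. For some $w$ and some $c\in\Sigma$ we have
$cu_i^{\pm1}E_w\subset R_\Lambda E_w$ for all $i$.

We may assume that $F\subset\Lambda$ and that $k$ is large. Iterating the
last inclusion, we find $C_1$ with the following property. Let $F_1$ be the
box obtained by enlarging $F$ by $C_1k$ in each direction of $\Lambda$. For
$n\in F^{+k}$ and $e\in E$, the element $c^{dk}u^ne$ is an integer combination
of the $u^me'$, $m\in F_1$, $e'\in E_w$, with coefficients of total size at
most $2^{C_1k}$. The endomorphism of $X$ dual to $c^{dk}$ is surjective, so it
preserves $\lambda$. Hence
$$\lambda\big(B(F^{+k},2^{-k-1})\big)\ge\lambda\big(B(F_1^{+w},2^{-(C_1+2)k})\big).$$

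Choose a non-zero $f\in R_\Lambda$ annihilating $M$, and $\delta_0$ such that
$4\delta_0$ times the $\ell^1$-norm of $f$ is less than one. Put
$V=k(k+L)^{r-1}$. There are $O(V)$ sites in $F_1^{+w}\setminus F^{+w}$.
Partitioning by the values at these sites and taking differences gives
$$\lambda\big(B(F_1^{+w},4\delta_0)\big)\ge e^{-O(V)}\lambda\big(B(F^{+w},2\delta_0)\big).$$
For $x\in B(F_1^{+w},4\delta_0)$ and $e'\in E_w$, lift the function
$m\mapsto(u^me')(x)$ on $F_1$ to $[-4\delta_0,4\delta_0]$. The lift satisfies
every linear equation given by a translate of $f$ supported in $F_1$. These
equations are independent, so their real solutions form a space of dimension
$O((k+L)^{r-1})$. Covering the unit ball of this space by balls of radius
$2^{-(C_1+2)k-1}$ and taking differences, we obtain
$$\lambda\big(B(F_1^{+w},2^{-(C_1+2)k})\big)\ge e^{-O(V)}\lambda\big(B(F_1^{+w},4\delta_0)\big).$$
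The three inequalities and \eqref{pack} prove the lemma. $\hfill\Box$

\medskip
From here to the end of Section 5 we fix an admissible prime $\p$, and take
$M=N=R_d/\p$ and $E=\{1\}$. We identify $X_N$ with the group of
$y\in\T^{\Z^d}$ annihilated by $\p$, and ``regular'' means regular for $\p$.
The case $L=1$ of the lemma and of its proof gives
\begin{equation}\label{ball}
\begin{gathered}
\lambda\big(B(\{0\}^{+k},2^{-k})\big)\ge e^{-Ck^r},\\
\dim\operatorname{span}\{u^n:|n|\le k\}\le Ck^{r-1}\quad\text{in }N\otimes\R.
\end{gathered}
\end{equation}

Fix a non-principal ultrafilter $\cU$ on the positive integers. For compact
$K\subset\R^d$ and $\eps>0$ put
$$K(\eps,L)=(LK)^{\eps L}\cap\Z^d,\qquad
B_{\eps,L}(K)=B\big(K(\eps,L),2^{-\eps L}\big),$$
$$\s_\eps(K)=\lim_{L\to\cU}L^{-r}\log\frac1{\lambda(B_{\eps,L}(K))},\qquad
\s(K)=\lim_{\eps\downarrow0}\s_\eps(K).$$
We call $\s(K)$ the {\it size\/} of $K$. It is monotone and translation
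invariant, and it is subadditive by \eqref{pack} and \eqref{diff}. The
definition and \eqref{ball} give
\begin{equation}\label{usc}
\lim_{\eta\downarrow0}\s(K^\eta)=\s(K),\qquad\s(I_t)\le C_0t^r.
\end{equation}

Let $W(F,H)\subset N$ be the set of sums $\sum_{n\in F}c_nu^n$ with $c_n\in\Z$
and $\sum|c_n|\le H$. Size can fail to be additive only because of a linear
relation.

\begin{lemma}\label{indep}
Suppose that $\s(K\cup K')<\s(K)+\s(K')$. Then for every $\eps>0$ and
$\cU$-almost every $L$, the sets $W(K(\eps,L),2^{\eps L})$ and
$W(K'(\eps,L),2^{\eps L})$ have a non-zero element in common.
\end{lemma}

{\it Proof.\/} If the conclusion fails for one $\eps$, it fails for all
smaller $\eps$. For such $\eps$ put $F=K(\eps/3,L)$,
$q=\lceil2^{2\eps L/3}L^{r+1}\rceil$ and
$\Phi(y)=\prod_{n\in F}\cos^{2q}(\pi y_n)$. Define $\Phi'$ from $K'$ in the
same way. For large $L$ the Fourier transform of $\Phi$ is supported in
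$W(F,2^{\eps L})$. Hence $\int\Phi\Phi'=\int\Phi\int\Phi'$ for $\cU$-almost
every $L$.

We have $\Phi\ge1/2$ on $B_{\eps,L}(K)$, and $\Phi\le\exp(-L^{r+1})$ outside
$B_{\eps/3,L}(K)$. By \eqref{ball},
$\int\Phi\le2\lambda(B_{\eps/3,L}(K))$, and likewise for $\Phi'$. Therefore
$$\lambda\big(B_{\eps,L}(K\cup K')\big)\le
16\,\lambda\big(B_{\eps/3,L}(K)\big)\lambda\big(B_{\eps/3,L}(K')\big).$$
Letting $\eps\to0$ contradicts the hypothesis. $\hfill\Box$

\medskip
For $a\in N$ let $y\mapsto ay$ be the dual endomorphism, so that
$(ay)_n=(u^na)(y)$.

\begin{lemma}\label{divide}
Let $a\in W(F_0,H)$ be non-zero. The set $\{y:ay\in B(F,\delta)\}$ is covered
by at most
$\lambda(B(F,2\delta))/\lambda(B(F+F_0,\delta/2H))$ translates of
$B(F+F_0,\delta/H)$.
\end{lemma}

{\it Proof.\/} Since $N$ is a domain, $y\mapsto ay$ preserves $\lambda$. It
maps $B(F+F_0,\delta/2H)$ into $B(F,\delta/2)$. Now apply \eqref{pack}.
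$\hfill\Box$

\medskip
We turn to the analogue of size for a general measure. Let $\Z^d$ act on a
standard probability space $\Omega$, and let $y:\Omega\to\T^{\Z^d}$ be
equivariant. Let $\cC$ be an invariant $\sigma$-algebra such that $gy$ is
$\cC$-measurable for all $g\in\p$. Thus, on each fibre over $\cC$, the values
of $y$ lie in one coset of $X_N$. To avoid boundary effects we assume that
there is an invariant $\cC$-measurable variable $\theta$, uniformly
distributed on $\T$ and independent of $y$. Let $\cD_\ell^F$ be the partition
recording which dyadic interval of length $2^{-\ell}$ contains $y_n+\theta$,
for each $n\in F$. Define
$$\h(K)=\lim_{\eps\downarrow0}\ \lim_{L\to\cU}L^{-r}
H\big(\cD_{\lceil\eps L\rceil}^{K(\eps,L)}\,\big|\,\cC\big).$$
This function too is monotone, subadditive and translation invariant.

\begin{lemma}\label{fano}
If $B(F,2^{-\ell})$ is covered by $m$ translates of
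$B(F',2^{-\ell'}|F'|^{-2})$, then
$H(\cD_{\ell'}^{F'}|\cD_\ell^F\vee\cC)\le\log m+3\ell'$.
\end{lemma}

{\it Proof.\/} Let $y^0$ be a conditionally independent copy of $y$ over
$\cD_\ell^F\vee\cC$. Conditioning on $y^0$ does not change the entropy in
question. Since $y-y^0\in B(F,2^{-\ell})$, a variable with $m$ values then
determines $y$ on $F'$ up to $2^{-\ell'}|F'|^{-2}$. This determines the atom
of $\cD_{\ell'}^{F'}$, unless some $y_n+\theta$ is that close to a dyadic
endpoint. The exception has probability at most $2/|F'|$, and Fano's
inequality completes the proof. $\hfill\Box$

\medskip
A {\it $\Lambda$-box\/} $Q$ of side $t$ is a translate in $\R^d$ of
$\{\sum t_ib_i:0\le t_i\le t\}$. We put $|Q|=t^r$, and denote by $Q[L]$ any
discrete $\Lambda$-box of side $\lceil tL\rceil$ at bounded Hausdorff distance
from $LQ$. For regular $\Lambda$ let $\sigma(\Lambda)$ be the entropy of its
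action on $(X_N,\lambda)$. This is positive by Lemma \ref{lsw}.

\begin{prop}\label{basic}
\begin{enumerate}
\item If $K\subset K'$, then $\h(K')\le\h(K)+\s(K')-\s(K)$.
\item Let $\Lambda$ be regular, and let $\cP=\cD_\ell^{\{0\}^{+w}}$, where $w$
and $\ell$ are large in terms of $\p$ and $\Lambda$. For $\Lambda$-boxes
$Q_1,\dots,Q_j$,
$$\h\Big(\bigcup Q_i\Big)=\lim_{L\to\cU}L^{-r}H\big(\cP^{\bigcup Q_i[L]}\,\big|\,\cC\big).$$
\item We have $h_\Lambda(\cP|\cC)=h_\Lambda(y|\cC)$. For a $\Lambda$-box $Q$,
$$\h(Q)=h_\Lambda(y|\cC)\,|Q|,\qquad\s(Q)=\sigma(\Lambda)\,|Q|.$$
\end{enumerate}
\end{prop}

{\it Proof.\/} Apply Lemma \ref{fano} with $F=K(\eps,L)$, $F'=K'(\eps,L)$ and
$\ell=\ell'=\lceil\eps L\rceil$. By \eqref{pack} we can take
$\log m\le L^r(\s_{2\eps}(K')-\s_{\eps/2}(K)+o(1))$. The term $3\ell'$ is
negligible because $r\ge2$. This proves (1).

For large $L$ the partition $\cP^{Q_i[L]}$ is coarser than
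$\cD_{\lceil\eps L\rceil}^{Q_i(\eps,L)}$. By Lemma \ref{thick} with
$k=\lceil2\eps L\rceil$ and Lemma \ref{fano}, the conditional entropy of the
second partition given the first and $\cC$ is $O(\eps L^r)$. This proves (2).

In particular $\h(Q)=h_\Lambda(\cP|\cC)|Q|$ for all large $w$ and $\ell$.
Letting them tend to infinity gives the first two assertions of (3). For the
last one, let $y$ have distribution $\lambda$ and let $\cC$ be generated by
$\theta$. Given $\theta$, each atom of $\cD_\ell^F$ has measure at most
$\lambda(B(F,2^{-\ell}))$, so $\h\ge\s$. Part (1) with $K=\emptyset$ gives
$\h\le\s$. $\hfill\Box$

\section{Two special subactions}

We need a direction in which a large box leaves nearby small boxes
independent, and another in which a large box almost determines them. The
first comes from a valuation, as do the shrinking subgroups of \cite{B}.

\begin{lemma}\label{val}
There are a subgroup $\Gamma\subset\Z^d$ of rank $d-1$, a vector $v\in\Z^d$
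and $A>0$ with the following property. Let $\rho>0$, let $S\subset\R\Gamma$
be compact, and let $Q\subset\rho v+\R\Gamma$ be compact with diameter at most
$\rho/A$. Then $\s(S\cup Q)=\s(S)+\s(Q)$.
\end{lemma}

{\it Proof.\/} Since $r\ge2$, some $u_i$ is transcendental over the prime
field of $\K$. Complete it to a transcendence basis, and regard $\K$ as a
function field in one variable over the field generated by the other members
of the basis. Let $\nu$ be the order of vanishing at a zero of $u_i$. Then
$\nu(u^n)=\langle\xi,n\rangle$ with $\xi\in\Z^d\setminus\{0\}$. A non-zero
integer combination $a$ of the $u^n$, $|n|\le k$, has a divisor of poles of
degree at most $Ck$. Hence $\nu(a)\le Ck$.

Let $\Gamma=\xi^\perp\cap\Z^d$, choose $v$ with $\langle\xi,v\rangle\le-1$,
and put $A=2C$. A non-zero combination of monomials from $S(\eps,L)$ has
valuation at least $-O(\eps L)$. A non-zero combination of monomials from
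$Q(\eps,L)$ has valuation at most $-\rho L/2+O(\eps L+1)$. For small $\eps$
and large $L$ they cannot be equal, so Lemma \ref{indep} applies.
$\hfill\Box$

\begin{lemma}\label{exp}
There is a regular subgroup $\Lambda_0$ such that, for every compact $K$ and
every $\gamma>0$, some $\Lambda_0$-box $Q$ satisfies
$\s(K\cup Q)\le\s(Q)+\gamma$.
\end{lemma}

{\it Proof.\/} In characteristic zero let $V\subset(\C^\times)^d$ be the
variety of $\p$, and let $U$ be the unit torus. We first choose $\Lambda_0$ of
rank $r$ so that
\begin{enumerate}
\item[(i)] $N$ is a finitely generated $R_{\Lambda_0}$-module;
\item[(ii)] in characteristic zero, some non-zero $b\in N$ vanishes at every
$z\in V\setminus U$ with $|z^m|=1$ for all $m\in\Lambda_0$.
\end{enumerate}
Note that (i) makes $\Lambda_0$ regular. It suffices to show that each
condition holds for all integer points of an open dense cone in the space of
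$r\times d$ matrices $P$, where the rows of $P$ generate $\Lambda_0$.

For (i) we use an argument going back to \cite{BG}. Let $\nu$ be a Krull
valuation of $\K$, and put $\Gamma_\nu=\{n:\nu(u^n)=0\}$. Fix a set $J$ of
$r+1$ coordinates. We claim that $\Gamma_\nu$ contains a member of a finite
set of non-zero vectors of $\Z^J$ which does not depend on $\nu$. In positive
characteristic this holds because the $u_i$, $i\in J$, satisfy a non-zero
polynomial, two of whose terms must have the same valuation. In
characteristic zero any $r$ of them satisfy such a polynomial. This gives an
equation $\nu(u^m)=j\nu(l)$, where $l$ is the residue characteristic (take
$j=0$ if it is zero), $m\ne0$, and $(m,j)$ belongs to a finite set. Omitting
a coordinate at which $m$ is non-zero, we get a second equation whose vector
is independent of $m$. Eliminating $\nu(l)$ proves the claim.

It follows that $\Gamma_\nu$ contains one of finitely many subgroups of rank
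at least $d-r$. Suppose that $\Lambda_0$ spans $\Q^d$ together with each of
them. Then every valuation ring of $\K$ containing the image of
$R_{\Lambda_0}$ contains all $u_i^{\pm1}$. So these elements are integral, and
(i) holds.

For (ii), consider the set of $(z,P)$ with $z\in V\setminus U$ and
$P\log|z|=0$. It is definable in the real exponential field, which is
o-minimal \cite{W}, and its dimension is at most $2(r-1)+rd-r$. By the fibre
dimension theorem \cite[Chapter 4]{D}, its fibre over $P$ has dimension at
most $r-2$ unless $P$ lies in a nowhere dense cone. For integer $P$ this fibre
is semialgebraic over $\Q$. It is then contained in a subvariety defined over
$\Q$ of dimension at most $r-2<\dim V$, which gives $b$.

Identify $\Lambda_0$ with $\Z^r$. Choose a finite set $E_0$ of monomials
generating $N$ over $R_{\Lambda_0}$, and let $N_k$ be the group generated by
the $u^me$, where $e\in E_0$, $m\in\Z^r$ and $|m|\le k$. Every $u^n$ with
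$|n|\le k$ lies in $N_{Ck}$. In characteristic $p$, a coordinate of norm less
than $1/p$ vanishes. Thus $B_{\eps,L}(Q)\subset B_{\eps,L}(K)$ for a large box
$Q$ centred at $0$, and we are done. From now on the characteristic is zero.

The Rees ring of $R_{\Lambda_0}$ for the filtration by cubes is Noetherian.
Hence finitely many relations suffice, in the following sense: for each $k$,
all relations among the generators of $N_k$ are integer combinations of
translates of these relations which involve only those generators. So there
is $\delta_1>0$, independent of $k$, such that a point $y$ of norm at most
$\delta_1$ on these generators lifts to a homomorphism $\tilde y:N_k\to\R$
bounded by $\delta_1$ on them. We extend $\tilde y$ linearly to
$N_k\otimes\R$.

For $x\in N\otimes\C$ let $\|x\|_1$ be the infimum of the $\ell^1$-norms of
its expansions in the $u^me$. Let $\|x\|_{\rm op}$ be the corresponding
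operator seminorm of multiplication by $x$. It is finite and
submultiplicative, and $\|u^m\|_{\rm op}\le1$ for $m\in\Lambda_0$. A
character of the resulting Banach algebra is therefore evaluation at a point
$z\in V$ with $|z^m|=1$ for all $m\in\Lambda_0$. By (ii) there is $\beta\ge1$
such that $|b(z)z^n|\le\beta$ for all such $z$ and {\it all\/} $n\in\Z^d$.
Given an integer $l\ge1$, the spectral radius formula provides $j$ such that
$$b^j,\qquad(bu_i^{l})^j,\qquad(bu_i^{-l})^j\qquad(1\le i\le d)$$
all have operator seminorm less than $(2\beta)^j$. Each of these elements
thus acts on $E_0$ by a real matrix of Laurent polynomials with
$\ell^1$-operator norm less than $(2\beta)^j$.

Put $J_k=d\lceil k/(jl)\rceil$ and $a=b^{jJ_k}$. For $|n|\le k$, the element
$au^n$ is a product of $J_k$ of the displayed elements and one monomial from a
finite set. So, for a constant $A$ depending on $l$ but not on $k$, we have
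$au^n\in N_{Ak}$. Moreover $au^n$ has a real expansion in the generators of
$N_{Ak}$ with $\ell^1$-norm at most $A(2\beta)^{jJ_k}$. Here
$jJ_k\le dk/l+dj$.

Now let $K\subset I_t$, $0<\eps\le\eta\le t$ and $k=\lceil2tL\rceil$. Choose
$l$ large in terms of $t$ and $\eta$, and then choose a large
$\Lambda_0$-box $Q$ centred at $0$. For all large $L$ we obtain
$a\in W(I_{\eta L}\cap\Z^d,2^{\eta L})$, and
$$|\tilde y(au^n)|\le2^{\eta L}\qquad\text{for }y\in B_{\eps,L}(Q),\ n\in K(\eps,L).$$
By \eqref{ball}, the vectors $(\tilde y(au^n))_n$ lie in a space of dimension
at most $Ck^{r-1}$. Hence $B_{\eps,L}(Q)$ is covered by $\exp(C'\eta L^r)$
translates of $\{y:ay\in B_{\eps,L}(K)\}$, where $C'$ depends only on $t$ and
$\p$. By Lemma \ref{divide}, the last set is covered by
$\exp(L^r(\s_{3\eta}(K)-\s(K)+o(1)))$ translates of $B_{\eps,L}(K)$. Using
\eqref{diff} and letting $\eps\to0$, we get
$$\s(K\cup Q)\le\s(Q)+C'\eta+\s_{3\eta}(K)-\s(K).$$
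It remains to take $\eta$ small. $\hfill\Box$

\section{Proportionality of entropy}

The next lemma provides tiles which are independent and which account for a
definite amount of size.

\begin{lemma}\label{tile}
Let $\Lambda$ be regular, let $Q$ be a compact subset of an affine $r$-plane,
and let $\gamma>0$. There is $c>0$ with the following property. If $K$ is
compact, $\s(K\cup Q)\ge\s(K)+\gamma$ and $\eta>0$, then there are
$\Lambda$-boxes $T_1,\dots,T_m\subset Q^\eta$ such that
$$\s\Big(K\cup\bigcup T_i\Big)=\s(K)+\sum\s(T_i),\qquad\sum\s(T_i)\ge c.$$
\end{lemma}

{\it Proof.\/} For $t\le1$ we can cover $Q$ by at most $C_Qt^{-r}$ cubes
$p+I_{t/2}$ with $p\in Q$. Fix an integer $A$ with $2^rC_QC_0/A\le\gamma/4$.
By \eqref{usc} there is $\rho\le\min(\eta,1/2A)$ with
$\s(K^{2A\rho})\le\s(K)+\gamma/4$. By the pigeonhole principle, some
$t\in\{A\rho,(A+1)\rho,\dots,(2A-1)\rho\}$ satisfies
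$$\Delta:=\s(I_{t+\rho})-\s(I_t)\le C_0(2A\rho)^r/A.$$
Let $T\subset I_\rho$ be a $\Lambda$-box containing $0$ with
$\s(T)=c_1\rho^r$, where $c_1>0$ depends only on $\Lambda$ and $\p$. Take a
maximal family of translates $T_i=T+p_i$, $p_i\in Q$, such that
$K_1=K\cup\bigcup_{i\le m}T_i$ has size $\s(K)+m\,\s(T)$. The family is finite
because $\s(K\cup Q^\eta)$ is finite.

Let $p\in Q$, and let $\eps$ be small. Put $F=I_t(\eps,L)$ and
$F_0=(T+p)(\eps,L)$. By maximality and Lemma \ref{indep}, for $\cU$-almost
every $L$ there is a non-zero
$$a\in W\big(K_1(\eps,L),2^{\eps L}\big)\cap W\big(F_0,2^{\eps L}\big).$$
The first representation of $a$ shows that
$$B_{2\eps,L}(K_1^t)\subset\{y:ay\in B(F,2^{-\eps L})\}.$$
We apply Lemma \ref{divide} to the second one. We have
$$(p+I_{t/2})(2\eps,L)\subset F+F_0\subset(p+I_{t+\rho})(2\eps,L).$$
So $B_{2\eps,L}(K_1^t)$ is covered by
$\exp(L^r(\s_{4\eps}(I_{t+\rho})-\s(I_t)+o(1)))$ translates of
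$B_{2\eps,L}(p+I_{t/2})$.

Use this for each cube in the cover of $Q$, apply \eqref{diff}, and let
$\eps\to0$. We obtain
$$\s(K_1^t\cup Q)\le\s(K_1^t)+C_Qt^{-r}\Delta\le\s(K_1^t)+\gamma/4.$$
On the other hand, subadditivity gives
$\s(K_1^t)\le\s(K)+\gamma/4+mC_0(2A\rho)^r$. Since
$\s(K\cup Q)\ge\s(K)+\gamma$, it follows that $mC_0(2A\rho)^r\ge\gamma/2$.
Thus $m\,\s(T)\ge c_1\gamma/(2C_0(2A)^r)$, and this bound depends on neither
$K$ nor $\eta$. $\hfill\Box$

\begin{prop}\label{prop}
There is a number $\kappa=\kappa(y|\cC)$ such that
$h_\Lambda(y|\cC)=\kappa\,\sigma(\Lambda)$ for every regular $\Lambda$.
Moreover $\h(K)\ge\kappa\,\s(K)$ for every compact $K\subset\R^d$.
\end{prop}

{\it Proof.\/} Put $\kappa_\Lambda=h_\Lambda(y|\cC)/\sigma(\Lambda)$. By
Proposition \ref{basic}, $\h(T)=\kappa_\Lambda\s(T)$ for every $\Lambda$-box
$T$. We claim that, for $K$ compact and $Q$ as in Lemma \ref{tile},
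\begin{equation}\label{key}
\h(K\cup Q)\le\h(K)+\kappa_\Lambda\big(\s(K\cup Q)-\s(K)\big).
\end{equation}
Fix $\gamma,\eta>0$, and enlarge $K$ repeatedly by the boxes of Lemma
\ref{tile}. Each step adds at least $c$ to the size, so the process ends with
a set $K_*\subset K\cup Q^\eta$ such that $\s(K_*\cup Q)<\s(K_*)+\gamma$.
Along the way $\s$ is additive and $\h$ is subadditive, whence
$\h(K_*)\le\h(K)+\kappa_\Lambda(\s(K_*)-\s(K))$. By Proposition
\ref{basic}(1),
$$\h(K\cup Q)\le\h(K_*)+\gamma\le\h(K)+\kappa_\Lambda\big(\s(K\cup Q^\eta)-\s(K)\big)+\gamma.$$
Letting $\gamma,\eta\to0$ proves \eqref{key}.

Taking $K=\emptyset$ and a $\Lambda'$-box for $Q$, we get
$\kappa_{\Lambda'}\le\kappa_\Lambda$ for any two regular subgroups. So all
these numbers have the same value $\kappa$. Finally, given $K$ and $\gamma$,
take the box $Q$ of Lemma \ref{exp}. Then \eqref{key} gives
$$\kappa\,\s(Q)=\h(Q)\le\h(K\cup Q)\le\h(K)+\kappa\big(\s(Q)+\gamma-\s(K)\big).$$
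Thus $\h(K)\ge\kappa\,\s(K)-\kappa\gamma$ for every $\gamma>0$. $\hfill\Box$

\section{Rigidity of invariant measures}

{\it Proof of Theorem \ref{measures}.\/}
Put $m_a=\E_\mu(\chi_a|\Pi)$ for $a\in M$. A probability measure on $X$ is the
Haar measure on a coset precisely when all its Fourier coefficients have
modulus $0$ or $1$. So we must show that $\Pi$ does not depend on $\Lambda$,
and that $|m_a|\in\{0,1\}$ almost everywhere.

By Lemma \ref{pinsker}(1), $m_a$ does not change when we pass to an
extension, or to a factor on which $\chi_a$ is defined. Also, $\Pi$ is
generated by the $m_a$. We may therefore replace $M$ by a finitely generated
submodule. We may then enlarge it as in Lemma \ref{filt}, lifting $\mu$ to an
invariant measure, which is possible since $\Z^d$ is amenable. Thus we assume
that
$$0=M_0\subset\dots\subset M_s=M,\qquad M_j=M_{j-1}+R_da_j,$$
where the annihilator of $a_j$ modulo $M_{j-1}$ is an admissible prime
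$\p_j$. Every subgroup that was regular for the original action is regular
for all the $\p_j$. We take $E=\{a_1,\dots,a_s\}$.

Let $\Omega=X\times\T$ carry the product of $\mu$ and Lebesgue measure, with
the trivial action on the second coordinate $\theta$. Let $\cB_j$ be generated
by $\theta$ and the characters in $M_j$, and put $y^j_n=(u^na_j)(x)$. For an
invariant $\sigma$-algebra $\cG$ of $X$, Proposition \ref{prop} applies to
$\p_j$, $y^j$ and $\cB_{j-1}\vee\cG$. Write
$\kappa_j(\cG)=\kappa(y^j|\cB_{j-1}\vee\cG)$, and write $\kappa_j$ when $\cG$
is trivial. Let $\sigma_j$ be the function $\sigma$ for $\p_j$. All entropies
are finite, so the addition formula gives
\begin{equation}\label{sum}
h_\Lambda(\cG)=\sum_{j=1}^s\big(\kappa_j-\kappa_j(\cG)\big)\,\sigma_j(\Lambda)
\end{equation}
for regular $\Lambda$. The terms are non-negative and $\sigma_j(\Lambda)>0$.
Hence whether $h_\Lambda(\cG)$ vanishes does not depend on $\Lambda$. Each
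Pinsker algebra is $\Z^d$-invariant, so they all coincide, and
$\kappa_j(\Pi)=\kappa_j$.

Put $\psi_a=\overline{m_a}\,\chi_a$, and let $\cQ$ be the invariant
$\sigma$-algebra generated by $\Pi$ and all the $\psi_a$. We shall show that
$\kappa_j(\cQ)=\kappa_j$ for each $j$. By \eqref{sum} this gives $\cQ=\Pi$.
Then $\chi_a$ agrees with a $\Pi$-measurable function on the set
$\{m_a\ne0\}$, so $|m_a|=1$ there, as required.

Fix $j$. Take $\Gamma$, $v$ and $A$ from Lemma \ref{val} for $\p_j$, and use
the definition of pure rank to choose a regular $\Lambda\subset\Gamma$. Let
$\cP_i$ be the partition of Proposition \ref{basic}(2) for $y^i$. We take $w$
and $\ell$ large enough for every $i$, and also for Lemma \ref{thick} applied
to $M$. Put
$$\cP=\bigvee_i\cP_i,\qquad
h_i=\kappa_i\sigma_i(\Lambda)=h_\Lambda(\cP_i|\cB_{i-1}\vee\Pi).$$
Let $S$ be the $\Lambda$-box of side one with corner $0$, put
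$S_\rho=S+\rho v$ for $0<\rho\le1$, and let
$$\cW_L=\cP^{S[L]}\vee\cB_0\vee\Pi.$$
We show that $\cW_L$ says almost nothing about $y^j$ on small parts of
$S_\rho[L]$, while it almost determines $\cQ$ there.

\medskip
{\it Step 1. If $Q\subset S_\rho$ is a $\Lambda$-box of diameter at most
$\rho/A$, then}
\begin{equation}\label{step1}
\lim_{L\to\cU}L^{-r}H\big(\cP_j^{Q[L]}\,\big|\,\cW_L\vee\cB_{j-1}\big)\ge h_j|Q|.
\end{equation}
Indeed, the addition formula gives
$$H\big(\cP^{S[L]}\,\big|\,\cB_{j-1}\vee\Pi\big)\le
L^r\Big(\sum_{i\ge j}h_i+o(1)\Big).$$
By the chain rule, the entropy of $\cP^{S[L]}\vee\cP_j^{Q[L]}$ given
$\cB_{j-1}\vee\Pi$ is at least
$$H\big(\cP_j^{S[L]\cup Q[L]}\,\big|\,\cB_{j-1}\vee\Pi\big)
+\sum_{i>j}H\big(\cP_i^{S[L]}\,\big|\,\cB_{i-1}\vee\Pi\big).$$
The terms with $i>j$ are $L^r(h_i+o(1))$. Along $\cU$, the first term is
$L^r(\h(S\cup Q)+o(1))$ by Proposition \ref{basic}(2). Proposition \ref{prop}
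and Lemma \ref{val} give
$$\h(S\cup Q)\ge\kappa_j\,\s(S\cup Q)=h_j(1+|Q|).$$
Subtracting the upper bound proves \eqref{step1}.

\medskip
{\it Step 2.\/} Let $(x,x')$ be a pair with both marginals $\mu$, conditionally
independent over $\cW_L$. For $\phi\in L^2(\mu)$ put
$$\mathsf V(\phi)=\limsup_{\rho\to0}\ \limsup_{L\to\infty}\ L^{-r}
\sum_{n\in S_\rho[L]}\E\,|\phi(\alpha^nx)-\phi(\alpha^nx')|^2.$$
{\it We claim that $\mathsf V$ vanishes on $L^2(\cQ)$.\/} The function
$\sqrt{\mathsf V}$ is a seminorm bounded by $2\|\phi\|_2$. The bounded
functions on which it vanishes form an algebra which is closed under
conjugation and contains $L^\infty(\Pi)$. So it suffices to treat
$\phi=\psi_a$.

The difference $D=x-x'$ lies in $B(S[L]^{+w},2^{-\ell})$. Apply Lemma
\ref{thick} with $k=\lceil2|v|\rho L\rceil$. For large $L$ we obtain a
function $\zeta$ of $D$ with at most $\exp(C\rho L^r)$ values, where $C$ is
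independent of $\rho$. It determines $\chi_a(\alpha^nD)$ up to $o(1)$,
uniformly in $n\in S_\rho[L]$.

Let $\tau>0$, and let $\cA$ be a finite partition of $X$ on whose atoms
$\chi_a$ varies by at most $\tau$. Choose $q$ by Lemma \ref{pinsker}(2), with
$\tau^2$ in place of $\tau$. Split $S_\rho[L]$ into $q^r$ sets $F$, each
contained in a coset of $q\Lambda$. Reading $\cA$ on either one of the two
coordinates, we have
\begin{align*}
\sum_{n\in F}H(\alpha^{-n}\cA\,|\,\zeta\vee\Pi)
&\ge H(\cA^F|\Pi)-H(\zeta)\\
&\ge|F|\big(H(\cA|\Pi)-\tau^2\big)-C\rho L^r.
\end{align*}
So the mutual information of $\alpha^{-n}\cA$ and $\zeta$ given $\Pi$ is at
most $\tau^2+Cq^r\rho$ on average over $n\in S_\rho[L]$.

Write $\approx$ when the mean square of the difference, averaged over these
$n$, is $O(\tau^2+q^r\rho)+o(1)$. Put $m(n)=m_a(\alpha^nx)=m_a(\alpha^nx')$.
Pinsker's inequality gives
$$\E\big(\chi_a(\alpha^nx)\,|\,\zeta\vee\Pi\big)\approx m(n)\approx
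\E\big(\chi_a(\alpha^nx')\,|\,\zeta\vee\Pi\big).$$
Now $\chi_a(\alpha^nx)=\chi_a(\alpha^nD)\,\chi_a(\alpha^nx')$, and the first
factor is determined by $\zeta$ up to $o(1)$. Hence
$m(n)\approx\chi_a(\alpha^nD)\,m(n)$. Since
$$|\psi_a(\alpha^nx)-\psi_a(\alpha^nx')|=|m(n)|\,|1-\chi_a(\alpha^nD)|,$$
we get $\mathsf V(\psi_a)=O(\tau^2)$. As $\tau$ is arbitrary, the claim
follows.

\medskip
{\it Step 3.\/} Suppose that $\kappa_j(\cQ)<\kappa_j$. By martingale
convergence there are $\tau>0$ and a finite $\cQ$-measurable partition $\cR$
such that
$$h_\Lambda(\cP_j\,|\,\cR^\Lambda\vee\cB_{j-1}\vee\Pi)<h_j-2\tau.$$
Apply Step 2 to the indicators of the atoms of $\cR$. By Fano's inequality we
can fix $\rho$ such that, for all large $L$,
$$\sum_{n\in S_\rho[L]}H(\alpha^{-n}\cR\,|\,\cW_L)\le\tau L^r.$$
Divide $S_\rho$ into equal $\Lambda$-boxes $Q$ of diameter at most $\rho/A$.
Choose the $Q[L]$ so that they tile $S_\rho[L]$ up to $O(L^{r-1})$ points. For
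each $Q$,
$$H\big(\cP_j^{Q[L]}\big|\cW_L\vee\cB_{j-1}\big)\le
H\big(\cR^{Q[L]}\big|\cW_L\big)+
H\big(\cP_j^{Q[L]}\big|\cR^{Q[L]}\vee\cB_{j-1}\vee\Pi\big).$$
By the addition formula, the last term is at most $(h_j-2\tau)|Q|L^r$ for
large $L$. The sum over $Q$ of the left side is therefore at most
$(h_j-\tau+o(1))L^r$. This contradicts \eqref{step1}. Hence
$\kappa_j(\cQ)=\kappa_j$, and the theorem is proved. $\hfill\Box$

\section{Rigidity of factors and joinings}

{\it Proof of Theorem \ref{factors}.\/}
The action on $X\times X$ has pure rank $r$. Let $J$ be the relatively
independent self-joining of $\lambda$ over $\cA$, and let
$J=\int J_\omega\,d\omega$ be its disintegration over $\Pi$. By Theorem
\ref{measures}, almost every $J_\omega$ is the Haar measure on a coset. Each
coordinate has completely positive entropy for a regular subgroup, so it is
independent of $\Pi$ by Lemma \ref{pinsker}(1). Thus both marginals of
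$J_\omega$ are $\lambda$. Define contractions $T_\omega$ of $L^2(\lambda)$ by
$$\langle T_\omega\phi,\phi'\rangle=\int\phi(x)\overline{\phi'(x')}\,dJ_\omega.$$
Their average is $\E(\,\cdot\,|\cA)$.

The pairs $(a,a')$ with $\langle T_\omega\chi_a,\chi_{a'}\rangle\ne0$ form a
subgroup of $M\times M$. It meets the two axes trivially, so it is the graph
of an isomorphism $\tau_\omega$ between subgroups of $M$. On the domain of
$\tau_\omega$ we have $T_\omega\chi_a=c_\omega(a)\chi_{\tau_\omega a}$, where
$c_\omega$ is a character. Outside the domain, $T_\omega\chi_a=0$.

For $\phi\in L^2(\cA)$ we have
$\int\langle T_\omega\phi,\phi\rangle\,d\omega=\|\phi\|^2$, so
$T_\omega\phi=\phi$ almost surely. By separability, almost every $T_\omega$
fixes all of $L^2(\cA)$. For such $\omega$ and $\phi\in L^2(\cA)$, the support
of $\hat\phi$ lies in the domain of $\tau_\omega$, and $\tau_\omega$ permutes
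each of the finite sets
\begin{equation}\label{levels}
\{a\in M:|\hat\phi(a)|=t\},\qquad t>0.
\end{equation}
These sets generate a submodule $M'$. Let $X'$ be its annihilator. Then
$\tau_\omega$ restricts to an automorphism of the group $M'$, and $T_\omega$
acts on $L^2(X/X')$ as composition with an affine automorphism.

Let $G$ be the group of all affine automorphisms of $X/X'$ which fix
$L^2(\cA)$ pointwise. It is normalized by $\alpha$. Its linear parts permute
each set \eqref{levels}, so they lie in a profinite group of automorphisms,
and $G$ is compact. A translation in $G$ is annihilated by all the sets
\eqref{levels}, so an element of $G$ is determined by its linear part.
Finally, a $G$-invariant function in $L^2(X/X')$ is fixed by almost every
$T_\omega$, and is therefore $\cA$-measurable. This proves the first
assertion.

Now suppose that $M$ is Noetherian and $X$ is connected, so that $M$ is
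torsion-free as a group. The linear action of $G$ on $M'\otimes\C$ is faithful
and has finite orbits. Hence $M'\otimes\C$ is a direct sum of isotypic
components, on each of which $G$ acts through a finite quotient. The
monomials $u^n$ permute these components. We claim that every non-zero
component has a finite orbit.

If not, the stabilizer of some component lies in the kernel $\Gamma$ of a
surjection $\Z^d\to\Z$. Choose $v$ mapping to $1$, a regular
$\Lambda\subset\Gamma$, and a non-zero vector $x$ in the component. The spaces
$u^{iv}\C[\Lambda]x$, $i\in\Z$, are linearly independent. Embed $M$ as in Lemma
\ref{filt}. As in the proof of Lemma \ref{thick}, $\Sigma^{-1}M$ is finitely
generated over $\Sigma^{-1}R_\Lambda$. By the Cayley--Hamilton theorem, $M$ is
annihilated by a polynomial $\sum_{i=0}^kc_iu^{iv}$ with $c_i\in R_\Lambda$
and $c_k\in\Sigma$. Independence gives $c_kx=0$. This is impossible, since
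$c_k$ acts injectively on $M\otimes\C$, and the claim is proved.

As $M'$ is finitely generated, there are only finitely many orbits of
non-zero components. So there are finitely many such components, and $G$ is
finite. $\hfill\Box$

\medskip
We end with the description of joinings. When $r=d-1$, the hypothesis on the
product holds as soon as each factor has pure rank $r$.

\begin{cor}\label{joinings}
Suppose that the product action on $X_1\times\dots\times X_k$ has pure rank
$r$. Every joining of the Haar measures is an average of Haar measures on
cosets of closed subgroups which project onto each $X_i$. The cosets are
parametrized equivariantly by a system which has zero entropy for every
regular subgroup. In addition, every measurable equivariant map from $X_1$ to
$X_2$ agrees almost everywhere with a continuous homomorphism followed by a
translation.
\end{cor}

{\it Proof.\/} Disintegrate the joining over $\Pi$ and apply Theorem
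\ref{measures}. Each coordinate is independent of $\Pi$, so the marginals of
the conditional measures are Haar measures. Hence the subgroups project onto
each $X_i$.

For an equivariant map $f$, the image of $\lambda$ under $x\mapsto(x,f(x))$ is
an invariant measure on $X_1\times X_2$ isomorphic to $(X_1,\lambda)$. Its
Pinsker algebra is trivial, so it is the Haar measure on a single coset. Since
it is carried by a graph, the underlying closed subgroup is the graph of a
homomorphism, which is necessarily continuous. $\hfill\Box$

\end{document}
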